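\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{quoteA}{Theorem \ref{weak}}
\newtheorem*{quoteB}{Theorem \ref{main}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{A hyperbolization theorem for Poincar\'{e} duality pairs in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a weak hyperbolization theorem for $PD3$ pairs which act as
convergence groups. Combined with the recent proof of Cannon's conjecture, it
shows that every $PD3$ subgroup of a hyperbolic group, and every discrete
$PD3$ group of isometries of a rank one symmetric space, is a $3$--manifold group.
\end{abstract}

\section{Introduction}

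Wall asked whether every Poincar\'{e} duality group of dimension $3$ is the
fundamental group of a closed aspherical $3$--manifold (see
\cite{Wall,Hillman}). In this paper we answer his question for a class of
convergence groups which includes all subgroups of hyperbolic groups and all
discrete isometry groups of rank one symmetric spaces.

We start with some background. A $PD3$ pair $(G,\partial G)$ is a group with a
finite family of surface subgroups, satisfying Poincar\'{e}--Lefschetz duality
\cite{BE}. Our pairs are orientable, and $G$ is a $PD3$ group if $\partial G$
is empty. Such pairs have canonical decompositions modelled on the JSJ
decomposition \cite{Kropholler,Castel,SS}. Reeves, Scott and Swarup showed
that the characteristic pieces are $3$--manifolds \cite{RSS1}, and that an
isomorphism of groups respects the boundaries of the remaining pieces
\cite{RSS2}. As they observe, this says less than Johannson's Deformation
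Theorem, which produces a homeomorphism of the remaining pieces themselves.
For $PD3$ pairs it is not known in general that those pieces are manifolds.

We consider pairs with \emph{toral boundary}, meaning that $\partial G$ is
empty or consists of copies of $\Z^{2}$. The pieces in question are then
\emph{atoroidal}, so that each subgroup isomorphic to $\Z^{2}$ is conjugate
into a boundary group. For an atoroidal pair, Wall's problem has two halves.
The first, known as weak hyperbolization, is to show that $G$ is hyperbolic
relative to $\partial G$. The second is to realize such a group as a Kleinian
group. Groves, Manning and Sisto \cite{GMS} reduced the second half to
Cannon's conjecture, which is proved in the recent preprint \cite{OpenAI}.

Much less is known about the first half. Even for $3$--manifold groups, the
only general proof is through geometrization. Kapovich and Kleiner \cite{KK}
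proved it for $CAT(0)$ $PD3$ groups, and Heim and Thomas \cite{HT} have
studied $PD3$ groups with suitable quasimorphisms. We assume instead that $G$
acts as a convergence group. We make no assumption of cocompactness,
quasiconvexity or finite presentability, and none on the Dehn function. Recall
that finitely presented subgroups of hyperbolic groups need not be hyperbolic
\cite{Brady}, even if they have a finite classifying space \cite{IMM}.

We write $VPC$ for virtually polycyclic. A countable group has \emph{property
A} if it acts amenably on some compact metrizable space \cite{HR}. This
property passes to subgroups, and it holds for hyperbolic groups and for linear
groups \cite{GHW}. Our results are the following.

\begin{quoteA}
Let $(G,\partial G)$ be a $PD3$ pair with toral boundary, such that $G$ has
property A and acts as a non-elementary convergence group on a compact
metrizable space.
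\begin{enumerate}
\item If $\partial G$ is empty, then $G$ is hyperbolic or splits over a
parabolic subgroup.
\item If the pair is atoroidal and the point stabilizers are $VPC$, then $G$
is hyperbolic relative to $\partial G$.
\end{enumerate}
\end{quoteA}

\begin{quoteB}
Let $(G,\partial G)$ be a $PD3$ pair with toral boundary, such that $G$ has
property A and acts as a convergence group on a compact metrizable space with
$VPC$ point stabilizers. Then $(G,\partial G)$ is the fundamental group pair
of a compact aspherical $3$--manifold.
\end{quoteB}

Theorem \ref{main} uses \cite{OpenAI}, and Theorem \ref{weak} does not. For
atoroidal pairs the hypothesis of Theorem \ref{main} is necessary as well as
sufficient.

Here is an outline of the proof. Mosher and Oertel \cite{MO} obtained a measured
lamination from a non-hyperbolic complex by taking a limit of least area discs.
Such discs are of little use without a manifold, so we use duality to replace
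them by $1$--cochains, as in the work of Kielak and Kropholler \cite{KiKr} and
Kielak and Nowak \cite{KN} on isoperimetric inequalities. In the limit we
obtain an invariant measure on subsets of $G$. In section \ref{cuts} we show
that the frontier of almost every such subset has one end and converges to a
single point of the compact space. Thus it behaves like a cut point. In section
\ref{splitting} we use this to split $G$, following the strategy of the cut
point theorem of Bowditch and Swarup \cite{BowTree,Swarup}. The theorems above
are deduced in section \ref{proofs}, and section \ref{applications} contains
some applications.

\section{Preliminaries\label{prelim}}

Let $G$ be a torsion free group of type $FP_{2}$. We choose a finite symmetric
generating set $S$, not containing $1$, and let $X$ be the $2$--skeleton of the
flag complex on the Cayley graph. Taking $S$ to be a large punctured ball, we
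arrange that $H_{1}(X;\Z)=0$. The action of $G$ on the simplices of $X$ is
free. We write $|g|$ for word length, $\|\cdot\|$ for the $\ell^{1}$ norm on
chains and cochains, and $C_{c}^{\ast}$ for the finitely supported integral
cochains of $X$.

As $C_{\ast}(X)$ is the beginning of a free resolution of $\Z$, we have
$H^{1}(G;\Z G)=H_{c}^{1}(X)$. Also, if $a$ is any integral $1$--cochain such
that $\delta a$ is finitely supported, then $\delta a$ defines a class in
$H^{2}(G;\Z G)$, and this class is zero if and only if $\delta a\in\delta
C_{c}^{1}$. We say that $G$ satisfies the \emph{linear inequality} if there is
a constant $N$ such that each element $z$ of $\delta C_{c}^{1}$ equals $\delta
b$ for some $b\in C_{c}^{1}$ with $\|b\|\leq N\|z\|$.

An action of $G$ on a compact metrizable space $M$ is a \emph{convergence
action} if it is properly discontinuous on triples of distinct points. We use
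the following standard facts \cite{Tukia,BowConv}. Each nontrivial element is
parabolic, with one fixed point, or loxodromic, with two. As $G$ is torsion
free, a subgroup is elementary if and only if it fixes a point. An elementary
subgroup is cyclic or parabolic, meaning that its nontrivial elements are
parabolic with a common fixed point. Virtually soluble subgroups are
elementary, and so are normalizers of nontrivial elementary subgroups. A
non-elementary group preserves no probability measure on $M$.

Suppose that $G$ is non-elementary. There is a compact metrizable topology on
$\overline{G}=G\sqcup M$, in which the points of $G$ are isolated, such that $G$
acts on $\overline{G}$ as a convergence group. This is the attractor sum of
\cite{Gerasimov}. Fix a metric $\rho$ on $\overline{G}$, and for $x\in G$ put
$\rho_{x}(p,q)=\rho(x^{-1}p,x^{-1}q)$. The convergence property says that for
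each $\eta>0$ there is $R(\eta)$ such that, for $x,y\in G$ and
$p\in\overline{G}$,
\begin{equation}
|x^{-1}y|>R(\eta)\ \text{ and }\ \rho_{x}(p,y)\geq\eta\quad\Longrightarrow
\quad\rho_{y}(p,x)<\eta.\label{conv}
\end{equation}
This has two immediate consequences. For fixed $g$, we have $\rho
(x,xg)\rightarrow0$ as $x\rightarrow\infty$. And for $p,q\in\overline{G}$ and
$\eta>0$, the set $\{x\in G:\rho_{x}(p,q)\geq\eta\}$ can accumulate only at $p$
or $q$.

The next two sections prove the following result.

\begin{theorem}
\label{key}Let $G$ be a torsion free group of type $FP_{2}$, with property A,
which acts as a non-elementary convergence group on $M$. Suppose that
$H^{1}(G;\Z G)=0$, and that no nontrivial element of $G$ fixes a nonzero
element of $H^{2}(G;\Z G)$. Then $G$ satisfies the linear inequality, or $G$
splits over an elementary subgroup.
\end{theorem}

\section{Random cuts\label{cuts}}

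In this section and the next, $G$ is as in Theorem \ref{key} and does not
satisfy the linear inequality.

A \emph{cut} is a nonempty proper subset $A$ of $G$, with characteristic
function $\chi_{A}$. Its \emph{sides} are $A$ and $G-A$. A \emph{frontier edge}
is an edge of $X$ joining the two sides. The \emph{frontier} of $A$ is the
subgraph of $X$ induced on the endpoints of the frontier edges. A \emph{flow} is
an antisymmetric function $v$ on oriented edges, with $|v|\leq1$, such that
$\sum_{s\in S}v(x,xs)=0$ for all $x$. As $H_{c}^{1}(X)=0$, a flow pairs to zero
with each finitely supported $1$--cocycle.

\begin{proposition}
\label{measure}There is a standard $\sigma$--finite measure space
$(\Omega,\mu)$, with $\mu\neq0$, on which $G$ acts freely and amenably,
preserving $\mu$. To each $\omega\in\Omega$ one can assign, measurably and
equivariantly, a cut $A_{\omega}$ with frontier $W_{\omega}$, a flow
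$v_{\omega}$, and a point $\xi_{\omega}\in M$, so that the following hold.
\begin{enumerate}
\item The set $\Omega_{1}=\{\omega:1\in W_{\omega}\}$ has finite measure.
\item $v_{\omega}=1$ on each oriented edge which enters $A_{\omega}$.
\item $W_{\omega}$ is connected.
\end{enumerate}
\end{proposition}

\begin{proof}
There are nonzero $b_{n}\in C_{c}^{1}$, each of least norm in $b_{n}+\delta
C_{c}^{0}$, such that $\|\delta b_{n}\|=o(\|b_{n}\|)$. Let $f$ be a finitely
supported real function on $G$, and choose $r$ uniformly in $[0,1)$. On each
edge, $\delta\lfloor f+r\rfloor$ takes one of two consecutive integer values and
has mean $\delta f$. As $b_{n}$ is integral, the mean of $\|b_{n}-\delta\lfloor
f+r\rfloor\|$ is $\|b_{n}-\delta f\|$. Hence $\|b_{n}-\delta f\|\geq\|b_{n}\|$.
The Hahn--Banach theorem now provides a flow $v_{n}$ with $\langle
v_{n},b_{n}\rangle=\|b_{n}\|$. Thus $v_{n}(e)=1$ whenever $b_{n}(e)>0$.

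Fix a maximal tree in $X$. For $x\in G$, let $f_{n,x}:G\rightarrow\Z$ be
obtained by integrating $x^{-1}b_{n}$ from $1$ along this tree. Each edge $e$
determines a loop with the tree, and this loop bounds a $2$--chain $D_{e}$.
Therefore
\begin{equation}
\sum_{x\in G}|\delta f_{n,x}(e)-b_{n}(xe)|\leq\|D_{e}\|\,\|\delta
b_{n}\|=o(\|b_{n}\|).\label{error}
\end{equation}
Let $K$ be a compact metrizable space on which $G$ acts amenably, and fix $z\in
K\times M$. Let $Z$ be the space of triples consisting of a cut, a flow and a
point of $K\times M$, with the product topology. It is the union of the compact
open sets $Z_{e}$ on which $e$ is a frontier edge. Define a measure on $Z$ by
placing an atom of mass $1/\|b_{n}\|$ at
\[
(\{f_{n,x}>k\},\ x^{-1}v_{n},\ x^{-1}z)
\]
for each $x\in G$ and $k\in\Z$ such that the first entry is a cut. Call it
$\mu_{n}$. Then $\mu_{n}(Z_{e})=\sum_{x}|\delta f_{n,x}(e)|/\|b_{n}\|$. By
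(\ref{error}), the sum of these masses over a set of orbit representatives for
the edges tends to $1$, and each sequence $\mu_{n}(Z_{e})$ is bounded. So a
subsequence converges vaguely to a nonzero Radon measure $\mu$.

Fix $g\in G$ and a finite set $F\subset G$. By (\ref{error}), the functions
$gf_{n,x}$ and $f_{n,xg^{-1}}$ differ on $F$ by an integer constant, up to an
error whose $\ell^{1}$ norm, summed over $x$, is $o(\|b_{n}\|)$. This norm
bounds the number of levels at which their superlevel sets disagree on $F$. It
follows that $\mu$ is $G$--invariant. Also the integral of $1-v(e)$, over the set
where $e$ enters the cut, is the limit of
\[
\frac{1}{\|b_{n}\|}\sum_{x}\max(\delta f_{n,x}(e),0)\,(1-v_{n}(xe)),
\]
which is zero by (\ref{error}). Thus 1) and 2) hold after discarding a null set.

To arrange 3), note that a triangle contains either no frontier edges of a cut
$A$ or two. Consider the equivalence relation on frontier edges generated by
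lying in a common triangle. The restriction of $\delta\chi_{A}$ to one class is a
cocycle, so it equals $\delta f$ for some $f$. Two edges of the class which
lie in a triangle give the same ordered pair of values of $f$. Hence $f$ takes
only two values, and the class is the set of frontier edges of a cut with
connected frontier, which is entered in the same direction as $A$. Replace $Z$
by the space of pairs consisting of a point of $Z$ and such a class, with
counting measure on the fibres. Finally take the product with the Bernoulli
shift $[0,1]^{G}$, to make the action free. The action is amenable, as there is
an equivariant map to $K$.
\end{proof}

We will discard invariant null sets without comment, and may replace $\Omega$ by
any invariant subset of positive measure. Each $W_{\omega}$ is infinite, since
otherwise $\delta\chi_{A_{\omega}}$ would be a finitely supported cocycle which
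pairs positively with $v_{\omega}$.

The invariance of $\mu$ gives the \emph{mass transport principle}
\[
\int\sum_{y\in G}F(\omega,1,y)\,d\mu=\int\sum_{y\in G}F(\omega,y,1)\,d\mu
\]
for each invariant measurable $F\geq0$. In particular, \emph{a subset of
$W_{\omega}$ which is chosen measurably and equivariantly is almost always empty
or infinite}. For if it is finite and nonempty, let each vertex of $W_{\omega}$
distribute unit mass equally over it. The mass sent out by $1$ has integral at
most $\mu(\Omega_{1})$, while each vertex of the subset receives infinite mass.

\begin{lemma}
\label{oneend}Almost every $W_{\omega}$ has one end.
\end{lemma}

\begin{proof}
The orbit relation on $\Omega_{1}$ is amenable and preserves a finite measure,
and the graphs $W_{\omega}$ form a graphing of it with bounded degree. By a
theorem of Adams \cite{Adams,JKL}, almost every $W_{\omega}$ has at most two
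ends. Suppose that $W=W_{\omega}$ has two ends for a set of $\omega$ of positive
measure.

Call a set $U$ of vertices of $W$ a \emph{half} if $U$ and $W-U$ are infinite
and are joined by only finitely many edges. These edges form the \emph{neck} of
$U$. Let $a_{U}$ be the restriction of $\delta\chi_{A_{\omega}}$ to the edges with
both endpoints in $U$. A triangle containing a frontier edge has all its
vertices in $W$, so $\delta a_{U}$ is finitely supported. Its class $\theta$ in
$H^{2}(G;\Z G)$ depends only on the end contained in $U$, and the other end gives
$-\theta$.

By hypothesis, and as $G$ is torsion free, $G$ acts freely on the set of pairs
$\{\pm\theta\}$ with $\theta\neq0$. Thus where $\theta\neq0$ we can choose a point
of $G$ equivariantly, and take the vertices of $W$ nearest to it. This is a
finite nonempty set, so $\theta=0$ almost always.

Hence $\delta a_{U}=\delta c_{U}$ for some $c_{U}\in C_{c}^{1}$. Say that a vertex
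$x$ of $W$ is $N$--good if some half $U$ has its neck in the $N$--ball of $W$ about
$x$, and admits such a $c_{U}$ with $\|c_{U}\|\leq N$. This is unchanged, after
increasing $N$ by a bounded amount, if we insist that $U$ contains a specified end.
For some $N$ there are $N$--good vertices, and so there are infinitely many. Choose
two which are far apart, with halves $U$ and $U^{\prime}$ containing the same end.
Their necks lie in disjoint connected sets, so we can suppose that $U^{\prime
}\subset U$. The set $U-U^{\prime}$ is finite, and can be made as large as we
like. Now $(a_{U}-c_{U})-(a_{U^{\prime}}-c_{U^{\prime}})$ is a finitely supported
cocycle, so that $\langle v_{\omega},a_{U}-a_{U^{\prime}}\rangle$ is bounded in
terms of $N$. But this pairing counts the frontier edges which lie in $U$ and not in
$U^{\prime}$. Each vertex of $U-U^{\prime}$ away from the neck of $U$ lies on such an
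edge, which is a contradiction.
\end{proof}

The next lemma is related to the lemma of Benjamini and Schramm \cite{BS} on
finite subsets of the plane, and to the arguments of \cite{Adams}. It is the
main use of the convergence action.

\begin{lemma}
\label{onepoint}Almost every $W_{\omega}$ has exactly one accumulation point
$\lambda_{\omega}$ in $M$.
\end{lemma}

\begin{proof}
Write $W$ and $\xi$ for $W_{\omega}$ and $\xi_{\omega}$. As $W$ has one end and
$\rho(x,xs)\rightarrow0$, its set of accumulation points is connected. So it
suffices to show that this set is countable.

Fix $\eta>0$ with $5\eta<\rho(1,\overline{G}-\{1\})$. Say that $x,y\in G$ are
\emph{distant} if $|x^{-1}y|>R(\eta)$. The \emph{shadow} of $x$ is the closed set
\[
\Sigma(x)=\{p\in\overline{G}:\rho_{x}(p,\xi)\geq2\eta\},
\]
which contains $x$ and does not contain $\xi$. If $x$ and $y$ are distant and $\rho
_{x}(y,\xi)\geq\eta$, then (\ref{conv}) gives $\rho_{y}(\xi,x)<\eta$. A second
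application of (\ref{conv}) then shows that
\begin{equation}
x\notin\Sigma(y),\quad\text{and}\quad\rho_{x}(p,y)<\eta\ \text{ for all }
p\in\Sigma(y).\label{shadow}
\end{equation}
The same argument with smaller constants shows that the $\rho_{x}$--diameter of
$\Sigma(y)$ tends to $0$ as $y\rightarrow\infty$ in $\Sigma(x)$.

For $x,y\in W$, call $x$ an \emph{ancestor} of $y$ if they are distant and
$\rho_{x}(y,\xi)\geq4\eta$. Then $\Sigma(y)$ is a proper subset of $\Sigma(x)$, by
(\ref{shadow}). The ancestors of $y$ can accumulate only at $\xi$, so each shadow
contains finitely many of them. If $y$ has an ancestor, let its \emph{parent}
$\pi y$ be an ancestor whose shadow contains as few ancestors of $y$ as possible. We
break ties by applying a fixed enumeration of $G$ to $y^{-1}\pi y$.

We claim that if $x$ is an ancestor of $y$ and is distant from $x^{\prime}=\pi y$,
then $\rho_{x}(x^{\prime},\xi)\geq\eta$. Otherwise $\rho_{x}(y,x^{\prime})\geq\eta$,
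so $\rho_{x^{\prime}}(y,x)<\eta$, and so $\rho_{x^{\prime}}(x,\xi)>3\eta$. By
(\ref{shadow}), we have $\Sigma(x)\subset\Sigma(x^{\prime})$ and $x^{\prime}
\notin\Sigma(x)$. This contradicts the choice of $x^{\prime}$.

Next we claim that if $x,y\in W$ and $\rho_{x}(y,\xi)\geq5\eta$, then some iterate
$y_{j}=\pi^{j}y$ is not distant from $x$. Suppose not. Assume inductively that
$y_{j}$ is defined and that $\rho_{x}(y_{j},\xi)\geq\eta$. As $y\in\Sigma(y_{j})$,
(\ref{shadow}) gives $\rho_{x}(y,y_{j})<\eta$. Hence $x$ is an ancestor of $y_{j}$.
Thus $y_{j+1}$ is defined, and the first claim continues the induction. The $y_{j}$
are distinct, as their shadows increase strictly. Their shadows all contain $y$, so
they converge to $\xi$. This contradicts $\rho_{x}(y_{j},\xi)\geq\eta$, and proves
the second claim.

Mass transport gives $\int_{\Omega_{1}}\#\pi^{-n}(1)\,d\mu\leq\mu(\Omega_{1})$ for
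every $n$. By Fatou's lemma, almost always each $z\in W$ has all the sets
$\pi^{-n}(z)$ finite, with $k=\liminf_{n}\#\pi^{-n}(z)$ finite. These sets are
disjoint and lie in $\Sigma(z)$. All but finitely many points of $\bigcup_{m}
\pi^{-m}(z)$ lie in the shadows of the points of $\pi^{-n}(z)$, and the diameters of
these shadows tend to $0$ with $n$. Hence $\bigcup_{m}\pi^{-m}(z)$ has at most $k$
accumulation points. Now fix $x\in W$. By the second claim, $W$ has only finitely many
accumulation points $p$ with $\rho_{x}(p,\xi)>5\eta$. Letting $\eta$ tend to $0$
along a sequence completes the proof.
\end{proof}

We next modify the cuts so that finite intersections become empty. Harmonic
functions were used in a similar way in Kapovich's account \cite{Kapovich} of
Gromov's proof of Stallings' theorem.

\begin{lemma}
\label{straighten}There is a measurable equivariant family of subsets $B_{\omega}$
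of $G$ with the following properties.
\begin{enumerate}
\item If a side of $A_{\omega}$ meets a side of $A_{\omega^{\prime}}$ in a finite
set, then the corresponding sides of $B_{\omega}$ and $B_{\omega^{\prime}}$ are
disjoint.
\item The formula $d(x,y)=\mu\{\omega:B_{\omega}\text{ separates }x\text{ from
}y\}$ defines a finite, left invariant and unbounded pseudometric on $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a function $f$ on $G$, let $Pf(x)$ be the average of $f(xs)$ over $s\in
S\cup\{1\}$. Let $\Pi$ be the corresponding self-adjoint averaging operator on
$L^{2}(\Omega)$. Its spectrum does not contain $-1$. If it contained $1$, there would
be almost invariant unit vectors $f_{n}$, and the measures $\xi_{\ast}(f_{n}^{2}\mu)$
would accumulate at an invariant probability measure on $M$. Hence $\|\Pi\|<1$.

Put $u_{n}(\omega)=P^{n}\chi_{A_{\omega}}(1)$. Then $u_{1}-u_{0}$ is bounded and
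supported in $\Omega_{1}$, and $u_{n+1}-u_{n}=\Pi^{n}(u_{1}-u_{0})$. So the limit
$h_{\omega}=\lim P^{n}\chi_{A_{\omega}}$ exists almost always, and $h_{\omega}
(1)-u_{0}(\omega)$ is square integrable. The set of $\omega$ with $h_{\omega}
\equiv1/2$ is invariant and of finite measure. Its image in $M$ shows that it is null.

Enumerate $G$ as $g_{0}=1,g_{1},\dots$, and let $x\in B_{\omega}$ if the first nonzero
term of the sequence $2h_{\omega}(xg_{i})-1$ is positive. Replacing $A_{\omega}$ by its
complement replaces $B_{\omega}$ by its complement. If $A_{\omega}\cap A_{\omega
^{\prime}}$ is finite then, as $G$ is infinite, $h_{\omega}+h_{\omega^{\prime}}\leq1$.
This implies that $B_{\omega}\cap B_{\omega^{\prime}}$ is empty, proving 1).

If $A_{\omega}$ and $B_{\omega}$ disagree at $1$, then $|h_{\omega}(1)-u_{0}
(\omega)|\geq1/2$. So this happens on a set of finite measure, and $d$ is finite.
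Suppose that $d$ is bounded. Then the functions $\omega\mapsto\chi_{A_{\omega}}(x)$, for
$x\in G$, form a bounded orbit in the affine Hilbert space $u_{0}+L^{2}(\Omega)$. Its
circumcentre is an invariant function. Let $F$ be the characteristic function of the set
where the circumcentre exceeds $1/2$. Then $F$ is invariant, and $f_{x}(\omega
)=\chi_{A_{\omega}}(x)-F(\omega)$ is integrable. By invariance,
\[
\sum_{s\in S}\int v_{\omega}(1,s)(f_{s}-f_{1})\,d\mu=-2\int f_{1}\sum_{s\in S}
v_{\omega}(1,s)\,d\mu=0.
\]
But part 2) of Proposition \ref{measure} shows that the left side is at least
$\mu(\Omega_{1})>0$.
\end{proof}

\section{Constructing a splitting\label{splitting}}

We will use the following special case of Guirardel's version of the Rips machine for
finitely generated groups \cite[Theorem 5.1 and Corollary 5.2]{Guirardel}.

\begin{theorem}
\label{rips}Let a finitely generated group act on an $\R$--tree with no fixed point.
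Suppose that arc stabilizers are abelian, and that an arc with nontrivial stabilizer has
the same stabilizer as each of its nondegenerate subarcs. Then the group is virtually
soluble, or splits over a virtually soluble subgroup.
\end{theorem}

For our group $G$, the conclusion is a splitting over an elementary subgroup.

Say that $\omega$ and $\omega^{\prime}$ are \emph{linked} if some bounded neighbourhood of
$W_{\omega}$ contains infinitely many vertices of $W_{\omega^{\prime}}$. In that case
$\lambda_{\omega}=\lambda_{\omega^{\prime}}$. Suppose that they are not linked. As
$W_{\omega^{\prime}}$ has one end, each bounded neighbourhood of it lies on one side of
$A_{\omega}$, apart from a finite set. We say that this side, and the corresponding side of
$B_{\omega}$, \emph{faces} $\omega^{\prime}$. Intersect the side of $A_{\omega}$ which does
not face $\omega^{\prime}$ with the side of $A_{\omega^{\prime}}$ which does not face $\omega$.
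The result has finite coboundary and infinite complement. As $G$ has one end, \emph{it is
finite, and so the corresponding sides of $B_{\omega}$ and $B_{\omega^{\prime}}$ are
disjoint}.

\begin{lemma}
\label{recurrence}Let $g\neq1$, and let $E,E^{\prime}\subset\Omega$ have finite measure. If
$\mu(E\cap g^{n}E)$ and $\mu(E^{\prime}\cap g^{n}E^{\prime})$ are bounded away from zero for
$n\geq1$, then the linked pairs in $E\times E^{\prime}$ have positive measure.
\end{lemma}

\begin{proof}
After removing sets of small measure, we can suppose that $W_{\omega}$ meets a fixed ball
about $1$ for all $\omega\in E\cup E^{\prime}$. The sets $(E\times E^{\prime})\cap
g^{n}(E\times E^{\prime})$ have measure bounded below and lie in a set of finite measure. So
the pairs which lie in infinitely many of them have positive measure. For such a pair, both
frontiers pass within a fixed distance of infinitely many powers of $g$.
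\end{proof}

Consider the $\sigma$--algebra of those measurable sets which contain both or neither of the
members of almost every linked pair. It has at most countably many atoms, which we call
\emph{clusters}, and $G$ permutes them. Replacing $\Omega$ by an invariant subset, we can
suppose that there are no clusters, or that $\Omega$ is their union.

\begin{proposition}
\label{noclusters}If there are no clusters, then $G$ splits over an elementary subgroup.
\end{proposition}

\begin{proof}
Take a probability measure equivalent to $\mu$. We can partition $\Omega$ into sets from our
$\sigma$--algebra of arbitrarily small measure, so almost no pair is linked. Thus almost every
two of the sets $B_{\omega}$ are nested. It follows that at most one of the three ways of
dividing four points of $G$ into two pairs is induced by a set of $\omega$ of positive measure.
Hence $d$ is a tree metric, and $G$ acts on an $\R$--tree, with unbounded orbits by Lemma
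\ref{straighten}. We take the tree spanned by $G$.

Suppose that $g\neq1$ fixes an arc of length $\ell>0$ in a segment $[x,y]$, where $x,y\in G$.
Let $E$ be the set of $\omega$ such that $B_{\omega}$ separates $x$ from $y$. As $[x,y]$ and
$g^{n}[x,y]$ share this arc, $\mu(E\cap g^{n}E)\geq\ell$ for all $n$. This contradicts Lemma
\ref{recurrence}. So arc stabilizers are trivial, and Theorem \ref{rips} applies.
\end{proof}

From now on, $\Omega$ is a union of clusters. A measurable function on a cluster which agrees
on almost every linked pair is essentially constant. In particular $\lambda$ is essentially
constant on each cluster. Thus \emph{the stabilizer of a cluster is elementary}.

The cuts in one cluster may cross each other, so we will treat each cluster as a piece of a
tree-like space and then shrink the pieces. This is modelled on the work of Dru\c{t}u and Sapir
\cite{DS} on tree-graded spaces.

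For a cluster $c$, let $Q_{c}$ be the set of measurable choices of a side of $B_{\omega}$ for
each $\omega\in c$, modulo null sets. Let $d_{c}$ be the measure of the set on which two choices
differ. Each $x\in G$ determines an element $x_{c}$ of $Q_{c}$, by choosing the sides which
contain $x$. If $e$ is another cluster then, for almost every $\omega\in c$, the side which faces
$\omega^{\prime}\in e$ is unchanged when $\omega^{\prime}$ is replaced by almost any point linked
to it. So this side is essentially independent of $\omega^{\prime}$, and we obtain an element
$\pi_{c}(e)$ of $Q_{c}$.

Let $Y$ be the set of tuples $y=(y_{c})$ such that $\sum_{c}d_{c}(y_{c},1_{c})$ is finite and,
for all distinct $c$ and $e$,
\begin{equation}
y_{c}=\pi_{c}(e)\quad\text{or}\quad y_{e}=\pi_{e}(c).\label{consistent}
\end{equation}
The group $G$ acts on $Y$. Each $x\in G$ defines a point of $Y$, by Fubini's theorem and the
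disjointness noted above. For distinct clusters we also have
\begin{equation}
\pi_{e}(c)\neq\pi_{e}(c^{\prime})\quad\Longrightarrow\quad\pi_{c}(e)=\pi_{c}(c^{\prime
}).\label{triple}
\end{equation}
Indeed, for a set of $\alpha\in e$ of positive measure, and almost all $\omega\in c$ and
$\omega^{\prime}\in c^{\prime}$, opposite sides of $A_{\alpha}$ face $\omega$ and $\omega^{\prime}$.
The side facing $\omega^{\prime}$ has finite intersection with the side of $A_{\omega}$ which does
not face $\alpha$. So the same side of $A_{\omega}$ faces both $\alpha$ and $\omega^{\prime}$.

For $a,b\in Y$, let $[a,b]$ be the set of clusters $c$ with $a_{c}\neq b_{c}$. For $t>0$, define
an invariant metric on $Y$ by
\[
d^{t}(a,b)=\sum_{c}w(c),\qquad\text{where }w(c)=\min(d_{c}(a_{c},b_{c})/t,\,1).
\]
We call $w(c)$ the \emph{weight} of $c$ in $[a,b]$.

\begin{lemma}
\label{Y}Let $a,b\in Y$.
\begin{enumerate}
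\item The set $[a,b]$ is linearly ordered by setting $c<e$ if $\pi_{c}(e)=b_{c}$ and $\pi
_{e}(c)=a_{e}$. If $c\in\lbrack a,b]$ and $e\notin\lbrack a,b]$, then $\pi_{e}(c)=a_{e}$.
\item For each initial segment $J$ of $[a,b]$, the tuple which agrees with $b$ on $J$ and with $a$
elsewhere lies in $Y$.
\item The spaces $(Y,d^{t})$ are roughly geodesic and Gromov hyperbolic, with constants
independent of $t$.
\item No nontrivial element of $G$ fixes four clusters in $[a,b]$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) Apply (\ref{consistent}) to $a$ and $b$. For distinct $c,e\in\lbrack a,b]$, this shows that
exactly one of $c<e$ and $e<c$ holds. Transitivity follows from (\ref{triple}). For the last
statement, one of $a_{c}$ and $b_{c}$ differs from $\pi_{c}(e)$, and $a_{e}=b_{e}$.

2) Condition (\ref{consistent}) is inherited from $a$ or $b$ unless one of the two clusters is in
$J$ and the other is in $[a,b]-J$. In that case it follows from 1).

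3) The points given by 2) form a rough geodesic from $a$ to $b$, with gaps of length at most $1$.
Now take four points of $Y$. Each cluster partitions them according to the value of its
coordinate. By (\ref{consistent}), any two of these partitions have blocks whose union is the
whole set. Hence at most two clusters give three or more blocks, and those which give two blocks
are pairwise nested. So on these four points $d^{t}$ is within $2$ of a tree metric.

4) Suppose that $g\neq1$ fixes $c_{1}<c_{2}<c_{3}<c_{4}$. For $i=2,3$, it preserves the subset of
$c_{i}$ on which $\pi_{c_{i}}(c_{i-1})$ and $\pi_{c_{i}}(c_{i+1})$ differ. These sets have finite
positive measure. As they lie in distinct clusters, this contradicts Lemma \ref{recurrence}.
\end{proof}

Put $L_{t}=\inf_{y\in Y}\max_{s\in S}d^{t}(y,sy)$. This does not decrease as $t$ decreases.

\begin{proposition}
\label{bounded}If $L_{t}$ is bounded, then $G$ splits over an elementary subgroup.
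\end{proposition}

\begin{proof}
Let $C\subset Y$ be the union, over $s\in S$, of the rough geodesics from $1$ to $s$ given by Lemma
\ref{Y}. It is uniformly quasiconvex for the metrics $d^{t}$. Given $y\in Y$, let $z$ be a point of
$C$ which is nearest to $y$, up to an error of $1$. As $1$ lies in both $C$ and $sC$, the points $z$
and $sz$ lie uniformly close to rough geodesics from $y$ and $sy$ to $1$, at equal distances from $y$
and $sy$. By hyperbolicity, $d^{t}(z,sz)\leq d^{t}(y,sy)+O(1)$. So there are $L$ and $z^{t}\in C$ with
$d^{t}(z^{t},sz^{t})\leq L$ for all $s\in S$ and all $t$.

Each coordinate takes finitely many values on $C$, and $C$ is closed under coordinatewise limits. Let
$z\in C$ be a limit of the $z^{t}$ along a sequence $t\rightarrow0$. For each cluster in $[z,sz]$, its
weight in $[z^{t},sz^{t}]$ is eventually $1$. Hence $[z,sz]$ has at most $L$ elements.

Form a bipartite graph whose vertices are the clusters and the points of $Y$, by joining $y$ to $c$ if
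$y_{e}=\pi_{e}(c)$ for all $e\neq c$. Two points joined to $c$ differ only in the coordinate $c$, so
there are no circuits. By parts 1) and 2) of Lemma \ref{Y}, the points $a$ and $b$ are joined by a path
whenever $[a,b]$ is finite. So the component containing $z$ is a $G$--invariant tree, and its edge
stabilizers are elementary. No cluster is fixed by $G$, as $G$ is non-elementary. No point of $Y$ is
fixed, as $d$ is unbounded. The result follows.
\end{proof}

\begin{proposition}
\label{unbounded}If $L_{t}\rightarrow\infty$ as $t\rightarrow0$, then $G$ splits over an elementary
subgroup.
\end{proposition}

\begin{proof}
We use the Bestvina--Paulin construction \cite{Bestvina,Paulin}. Take an ultralimit of the spaces
$(Y,d^{t}/L_{t})$ along a sequence $t\rightarrow0$, based at points which each $s\in S$ moves by at most
$2$. By part 3) of Lemma \ref{Y}, the limit is an $\R$--tree. The definition of $L_{t}$ shows that $G$
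acts on it with no fixed point. We will check the hypotheses of Theorem \ref{rips}.

First fix $t$, and suppose that $g$ moves each of $a,b\in Y$ by at most $r$ in the metric $d^{t}$. Give
$c\in\lbrack a,b]$ the \emph{position} $p(c)=\sum_{e<c}w(e)$, which is a strictly increasing function of
$c$. The point of the rough geodesic corresponding to $\{e:e<c\}$ has coordinate $\pi_{e}(c)$ for every
$e\neq c$. Thus a cluster in an interval determines a point of $Y$, up to an error of $1$, independently
of the interval.

Call $c$ \emph{central} if the total weights before it and after it both exceed $r$. If $c$ is central,
then $(ga)_{c}=a_{c}$. For otherwise (\ref{consistent}) gives $(ga)_{e}=\pi_{e}(c)=b_{e}$ for all $e<c$,
so that $d^{t}(a,ga)>r$. Similarly $(gb)_{c}=b_{c}$. The same holds with $[a,b]$ and $[ga,gb]$
interchanged. As $gc$ is central in $[ga,gb]$, it lies in $[a,b]$ with the same weight as $c$, and $g$
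preserves the order of central clusters. Further, a third cluster $e$ lies between $c$ and $c^{\prime}$,
in any interval containing both, precisely when $\pi_{e}(c)\neq\pi_{e}(c^{\prime})$. It follows that there
is a number $\tau(g)$ such that
\[
p(gc)=p(c)+\tau(g)\quad\text{for all central }c.
\]
Comparing distances from $a$ and $ga$ gives $|\tau(g)|\leq r+1$.

Now let $J$ be a nondegenerate arc in the limit tree, with endpoints represented by $a^{t}$ and $b^{t}$.
For elements which fix $J$, the preceding applies with $r=o(L_{t})$. If $g$ and $h$ fix $J$, their
commutator therefore preserves the positions of all clusters in the middle third of $[a^{t},b^{t}]$, and so
fixes these clusters. As weights are at most $1$, the number of such clusters tends to infinity. By part 4)
of Lemma \ref{Y}, the commutator is trivial. So arc stabilizers are abelian.

Finally suppose that $h\neq1$ fixes $J$, and that $g$ fixes a nondegenerate subarc $I$. Then $g$ and $h$
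commute. Also $\tau(h)\neq0$ for almost all $t$, again by part 4) of Lemma \ref{Y}. Choose clusters
$c^{t}\in\lbrack a^{t},b^{t}]$ which represent the midpoint of $I$. As $0<|\tau(h)|=o(L_{t})$, each point of
$J$ is represented by clusters of the form $h^{n}c^{t}$, where $n$ depends on $t$. Since $g$ commutes with
$h$, it moves $h^{n}c^{t}$ by the same amount as $c^{t}$, which is $o(L_{t})$. Hence $g$ fixes $J$.
\end{proof}

Propositions \ref{noclusters}, \ref{bounded} and \ref{unbounded} complete the proof of Theorem \ref{key}.

\section{Proof of the main results\label{proofs}}

Let $(G,\partial G)$ be a $PD3$ pair with toral boundary. Then $G$ is torsion free and of type $FP$. Let
$\mathcal{D}$ be the disjoint union of the coset spaces $G/T$, for $T$ in $\partial G$, and let $\Delta$ be
the kernel of the augmentation $\Z\mathcal{D}\rightarrow\Z$. Duality \cite{BE} gives isomorphisms
$H^{k}(G;V)\cong H_{3-k}(G,\partial G;V)$. Thus $H^{1}(G;\Z G)=0$ and $H^{2}(G;\Z G)\cong\Delta$. If $\partial
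G$ is nonempty, then $G$ has cohomological dimension $2$.

\begin{proposition}
\label{relhyp}If $G$ satisfies the linear inequality, for a set $S$ containing generators of each boundary
group, then $G$ is hyperbolic relative to $\partial G$.
\end{proposition}

\begin{proof}
Form a $2$--complex $\widehat{X}$ from $X$ by coning off the connected subgraph spanned by each coset in
$\mathcal{D}$. It is connected, and $H_{1}(\widehat{X};\Z)=0$. The action of $G$ is cocompact, is free on
edges, and has the conjugates of the boundary groups as its nontrivial vertex stabilizers. By a theorem of
Mart\'{\i}nez-Pedroza \cite{MP}, which extends work of Gersten, it suffices to show that each integral
$1$--cycle $z$ in $\widehat{X}$ bounds a $2$--chain of norm $O(\|z\|)$.

Let $D_{\ast}$ be the chain complex of $\widehat{X}$ relative to the cone points, extended by free modules in
degrees at least $3$ so as to be exact in degrees at least $2$. Its only homology is $\Delta$ in degree $1$, or
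$\Z$ in degree $0$ if $\partial G$ is empty. Extend $C_{\ast}(X)$ to a free resolution $P_{\ast}$ of $\Z$, and
put $E_{i}=\operatorname{Hom}_{G}(P_{3-i},\Z G)$, regarded as a left module. Thus $E_{2}\rightarrow E_{1}$ is
$\delta:C_{c}^{1}\rightarrow C_{c}^{2}$. As $G$ is of type $FP$, the complex $E_{\ast}$ is chain homotopy
equivalent to a finite complex of projectives. By duality it has the same homology as $D_{\ast}$, concentrated
in one degree. So there are inverse chain homotopy equivalences $\phi:D_{\ast}\rightarrow E_{\ast}$ and
$\psi:E_{\ast}\rightarrow D_{\ast}$. Let $h$ be a homotopy from $\psi\phi$ to the identity.

As $z$ is a boundary, so is $\phi z$. The linear inequality gives $\phi z=\delta b$ with $\|b\|\leq N\|\phi z\|$.
Then $z=\partial(\psi b+hz)$. Homomorphisms between finitely generated free $\Z G$--modules are bounded in the
$\ell^{1}$ norm, so this filling has norm $O(\|z\|)$.
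\end{proof}

\begin{lemma}
\label{algebra}Suppose that the pair is atoroidal, and that $G$ is a non-elementary convergence group with $VPC$
point stabilizers. Then no nontrivial element of $G$ fixes a nonzero element of $\Delta$, and $G$ does not split
over a $VPC$ subgroup.
\end{lemma}

\begin{proof}
Let $C$ be a $VPC$ subgroup. It has infinite index, as $G$ is non-elementary. By duality and Shapiro's lemma, the
long exact sequence of the pair with coefficients $\Z[G/C]$ takes the form
\begin{align*}
0 & \rightarrow H_{2}(C;\Z\mathcal{D})\rightarrow H_{2}(C;\Z)\rightarrow H^{1}(G;\Z[G/C])\\
& \rightarrow H_{1}(C;\Z\mathcal{D})\rightarrow H_{1}(C;\Z).
\end{align*}
The initial zero is $H^{0}(G;\Z[G/C])$.

The stabilizer $T$ of a point of $\mathcal{D}$ is parabolic. Let $p$ be its fixed point in the compact space. Then
$G_{p}$ is $VPC$ of Hirsch length $2$. Suppose that the stabilizers of two distinct points of $\mathcal{D}$ intersect
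nontrivially. Then both lie in the same group $G_{p}$, so their intersection $C$ is isomorphic to $\Z^{2}$. But now
$H_{2}(C;\Z\mathcal{D})$ has rank at least $2$ and injects into $H_{2}(C;\Z)=\Z$, which is absurd. So a nontrivial
element fixes at most one point of $\mathcal{D}$. As $G_{p}$ commensurates $T$, it follows that $G_{p}=T$. A nonzero
element of $\Delta$ has finite support with at least two points. As $G$ is torsion free, the first assertion follows.

If $G$ splits over $C$, the Bass--Serre tree gives a nonzero class in $H^{1}(G;\Z[G/C])$. If $C$ acts freely on
$\mathcal{D}$, then it contains no $\Z^{2}$, so it is cyclic, and the sequence shows that this cohomology group is
zero. Otherwise $C$ contains a nontrivial element of some $T$, and so lies in $G_{p}=T$. Then $C$ fixes one point of
$\mathcal{D}$ and acts freely on the rest. Hence $H_{i}(C;\Z\mathcal{D})\rightarrow H_{i}(C;\Z)$ is an isomorphism for
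$i=1,2$, and again the cohomology group is zero.
\end{proof}

We can now prove the two theorems stated in the introduction.

\begin{theorem}
\label{weak}Let $(G,\partial G)$ be a $PD3$ pair with toral boundary, such that $G$ has property A and acts as a
non-elementary convergence group on a compact metrizable space.
\begin{enumerate}
\item If $\partial G$ is empty, then $G$ is hyperbolic or splits over a parabolic subgroup.
\item If the pair is atoroidal and the point stabilizers are $VPC$, then $G$ is hyperbolic relative to $\partial G$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case 1) we have $H^{2}(G;\Z G)=0$, so Theorem \ref{key} applies. There is no splitting over a cyclic subgroup $C$, as
$H^{1}(G;\Z[G/C])\cong H_{2}(C;\Z)=0$. So either $G$ splits over a parabolic subgroup or it satisfies the linear
inequality. In case 2), Lemma \ref{algebra} shows that Theorem \ref{key} applies and that $G$ does not split over an
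elementary subgroup. So $G$ satisfies the linear inequality. Now apply Proposition \ref{relhyp}.
\end{proof}

\begin{theorem}
\label{main}Let $(G,\partial G)$ be a $PD3$ pair with toral boundary, such that $G$ has property A and acts as a
convergence group on a compact metrizable space with $VPC$ point stabilizers. Then $(G,\partial G)$ is the fundamental
group pair of a compact aspherical $3$--manifold.
\end{theorem}

\begin{proof}
The result is known when $G$ is $VPC$ (see \cite{Wall}). If the boundary is nonempty, the manifold is then an
$I$--bundle over the torus or Klein bottle.

Next suppose that the pair is atoroidal and that $G$ is not $VPC$. Then the action is non-elementary, and $G$ is hyperbolic
relative to $\partial G$, by Theorem \ref{weak}. If $\partial G$ is empty, the Gromov boundary of $G$ is $S^{2}$ by
\cite{BM}. Cannon's conjecture, proved in \cite{OpenAI}, states that a hyperbolic group with boundary $S^{2}$ acts properly
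and cocompactly by isometries on $\mathbb{H}^{3}$. As $G$ is torsion free, the quotient is the required manifold.

If $\partial G$ is nonempty, the Bowditch boundary is $S^{2}$ by \cite{MW,TW}. It is shown in \cite{GMS} that, given Cannon's
conjecture, a torsion free group which is hyperbolic relative to copies of $\Z^{2}$ and has Bowditch boundary $S^{2}$ is
Kleinian. Let $N$ be an irreducible compact core of $\mathbb{H}^{3}/G$. Its boundary is incompressible, as $G$ has one end, and
consists of tori, as duality gives $\chi(G)=0$. The boundary groups of $N$ represent the conjugacy classes of maximal rank two
abelian subgroups of $G$, each class occurring once. The same holds for $\partial G$, by the proof of Lemma \ref{algebra}. So $N$
realizes the pair.

In the remaining case we use the torus decomposition \cite{Kropholler,Castel,SS}. This expresses $G$ as a finite graph of groups
with edge groups $\Z^{2}$, in which the boundary groups are elliptic. Each vertex group, together with the incident edge groups
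and the boundary groups which it carries, is a $PD3$ pair which is atoroidal, or is $VPC$, or has an infinite cyclic normal
subgroup. Our hypotheses pass to the vertex groups. A vertex group with an infinite cyclic normal subgroup is elementary, and so
is $VPC$. Thus each vertex pair is realized by a compact aspherical $3$--manifold with incompressible boundary. Every isomorphism
between the fundamental groups of two tori is induced by a homeomorphism, so we can glue these manifolds according to the graph
of groups. The result is aspherical and realizes $(G,\partial G)$.
\end{proof}

\section{Applications and further remarks\label{applications}}

\begin{corollary}
\label{examples}Let $(G,\partial G)$ be a $PD3$ pair with toral boundary. It is the fundamental group pair of a compact aspherical
$3$--manifold in each of the following cases.
\begin{enumerate}
\item $G$ is a subgroup of a hyperbolic group. In this case $\partial G$ is empty and the manifold is hyperbolic.
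\item $G$ is a subgroup of a group which is hyperbolic relative to $VPC$ subgroups.
\item $G$ is a discrete group of isometries of a rank one symmetric space of noncompact type, of any dimension.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $G$ acts as a convergence group on the Gromov boundary, the Bowditch boundary, or the sphere at infinity. The point
stabilizers are virtually cyclic in case 1), $VPC$ in case 2), and finitely generated and virtually nilpotent in case 3). Property
A holds by \cite{Ozawa} in the first two cases and by \cite{GHW} in the third. So Theorem \ref{main} applies. In case 1), $G$
contains no $\Z^{2}$, so the manifold constructed is closed and hyperbolic.
\end{proof}

The known non-hyperbolic subgroups of hyperbolic groups in \cite{Brady,IMM} are kernels of maps onto $\Z$. The next result shows that
such a kernel cannot be a $PD3$ group. It does not depend on Cannon's conjecture.

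\begin{corollary}
A $PD3$ subgroup of a hyperbolic group is hyperbolic, and has finite index in its normalizer. Hence a hyperbolic $PD4$ group has no
epimorphism onto $\Z$ with kernel of type $FP_{2}$.
\end{corollary}

\begin{proof}
The subgroup is hyperbolic by Theorem \ref{weak}. It does not split over a cyclic subgroup, so its outer automorphism group is finite
\cite{Paulin,BF}. Its centralizer is also finite, so it has finite index in its normalizer. For the last statement, we can pass to a
subgroup of index at most $2$ and suppose the $PD4$ group is orientable. The kernel would then be a $PD3$ group, by \cite{HK}.
\end{proof}

For the pairs in Theorem \ref{main}, an isomorphism of groups is induced by a homotopy equivalence of $3$--manifolds. When the boundary is
nonempty, Johannson's theorem therefore applies, and the equivalence of boundaries found in \cite{RSS2} extends to a homeomorphism of the
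pieces.

By geometrization, an atoroidal compact aspherical $3$--manifold with toral boundary either has $VPC$ fundamental group or has a hyperbolic
interior of finite volume. In the second case its group has property A, and acts on $S^{2}$ as a convergence group with abelian point
stabilizers. Thus Wall's problem for pairs with toral boundary is equivalent to finding such actions, on arbitrary compact metrizable spaces,
and verifying property A, for the atoroidal pieces.

We do not prove that these actions always exist, so the general problem remains open. Nor do we treat boundary groups of higher genus. Property
A was used only to bound the number of ends in Lemma \ref{oneend}, and we do not know how to dispense with it there.

\begin{thebibliography}{99}
\small

\bibitem{Adams} S. Adams, Trees and amenable equivalence relations, \emph{Ergodic Theory Dynam. Systems} 10 (1990).

\bibitem{BS} I. Benjamini and O. Schramm, Recurrence of distributional limits of finite planar graphs, \emph{Electron. J. Probab.} 6 (2001).

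\bibitem{Bestvina} M. Bestvina, Degenerations of the hyperbolic space, \emph{Duke Math. J.} 56 (1988).

\bibitem{BF} M. Bestvina and M. Feighn, Stable actions of groups on real trees, \emph{Invent. Math.} 121 (1995).

\bibitem{BM} M. Bestvina and G. Mess, The boundary of negatively curved groups, \emph{J. Amer. Math. Soc.} 4 (1991).

\bibitem{BE} R. Bieri and B. Eckmann, Relative homology and Poincar\'{e} duality for group pairs, \emph{J. Pure Appl. Algebra} 13 (1978).

\bibitem{BowConv} B. H. Bowditch, Convergence groups and configuration spaces, in \emph{Geometric group theory down under}, de Gruyter, 1999.

\bibitem{BowTree} B. H. Bowditch, Treelike structures arising from continua and convergence groups, \emph{Mem. Amer. Math. Soc.} 139 (1999).

\bibitem{Brady} N. Brady, Branched coverings of cubical complexes and subgroups of hyperbolic groups, \emph{J. London Math. Soc.} 60 (1999).

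\bibitem{Castel} F. Castel, Centralisateurs d'\'{e}l\'{e}ments dans les $PD(3)$-paires, \emph{Comment. Math. Helv.} 82 (2007).

\bibitem{DS} C. Dru\c{t}u and M. Sapir, Groups acting on tree-graded spaces and splittings of relatively hyperbolic groups, \emph{Adv. Math.} 217 (2008).

\bibitem{Gerasimov} V. Gerasimov, Floyd maps for relatively hyperbolic groups, \emph{Geom. Funct. Anal.} 22 (2012).

\bibitem{GMS} D. Groves, J. F. Manning and A. Sisto, Boundaries of Dehn fillings, \emph{Geom. Topol.} 23 (2019).

\bibitem{GHW} E. Guentner, N. Higson and S. Weinberger, The Novikov conjecture for linear groups, \emph{Publ. Math. IH\'{E}S} 101 (2005).

\bibitem{Guirardel} V. Guirardel, Actions of finitely generated groups on $\R$-trees, \emph{Ann. Inst. Fourier} 58 (2008).

\bibitem{HT} P. Heim and W. Thomas, Quasimorphisms and Poincar\'{e} duality in dimension 3, arXiv:2606.18034.

\bibitem{HR} N. Higson and J. Roe, Amenable group actions and the Novikov conjecture, \emph{J. Reine Angew. Math.} 519 (2000).

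\bibitem{Hillman} J. A. Hillman, Some questions on subgroups of 3-dimensional Poincar\'{e} duality groups, arXiv:1608.01407.

\bibitem{HK} J. A. Hillman and D. H. Kochloukova, Finiteness conditions and $PD_{r}$-group covers of $PD_{n}$-complexes, \emph{Math. Z.} 256 (2007).

\bibitem{IMM} G. Italiano, B. Martelli and M. Migliorini, Hyperbolic 5-manifolds that fiber over $S^{1}$, \emph{Invent. Math.} 231 (2023).

\bibitem{JKL} S. Jackson, A. S. Kechris and A. Louveau, Countable Borel equivalence relations, \emph{J. Math. Log.} 2 (2002).

\bibitem{Kapovich} M. Kapovich, Energy of harmonic functions and Gromov's proof of Stallings' theorem, \emph{Georgian Math. J.} 21 (2014).

\bibitem{KK} M. Kapovich and B. Kleiner, The weak hyperbolization conjecture for 3-dimensional CAT(0) groups, \emph{Groups Geom. Dyn.} 1 (2007).

\bibitem{KiKr} D. Kielak and P. Kropholler, Isoperimetric inequalities for Poincar\'{e} duality groups, \emph{Proc. Amer. Math. Soc.} 149 (2021).

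\bibitem{KN} D. Kielak and P. W. Nowak, Coboundary expansion and Gromov hyperbolicity, preprint, 2023.

\bibitem{Kropholler} P. H. Kropholler, An analogue of the torus decomposition theorem for certain Poincar\'{e} duality groups, \emph{Proc. London Math. Soc.} 60 (1990).

\bibitem{MW} J. F. Manning and O. Wang, Cohomology and the Bowditch boundary, \emph{Michigan Math. J.} 69 (2020).

\bibitem{MP} E. Mart\'{\i}nez-Pedroza, A note on fine graphs and homological isoperimetric inequalities, \emph{Canad. Math. Bull.} 59 (2016).

\bibitem{MO} L. Mosher and U. Oertel, Spaces which are not negatively curved, \emph{Comm. Anal. Geom.} 6 (1998).

\bibitem{OpenAI} OpenAI, A modulus proof of Cannon's conjecture, preprint, September 2026, github.com/openai/math.

\bibitem{Ozawa} N. Ozawa, Boundary amenability of relatively hyperbolic groups, \emph{Topology Appl.} 153 (2006).

\bibitem{Paulin} F. Paulin, Outer automorphisms of hyperbolic groups and small actions on $\R$-trees, in \emph{Arboreal group theory}, Springer, 1991.

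\bibitem{RSS1} L. Reeves, P. Scott and G. A. Swarup, Comparing decompositions of Poincar\'{e} duality pairs, arXiv:2003.00311.

\bibitem{RSS2} L. Reeves, P. Scott and G. A. Swarup, A deformation theorem for Poincar\'{e} duality pairs in dimension 3, arXiv:2006.15684.

\bibitem{SS} P. Scott and G. A. Swarup, Canonical decompositions for Poincar\'{e} duality pairs, arXiv:math/0703890.

\bibitem{Swarup} G. A. Swarup, On the cut point conjecture, \emph{Electron. Res. Announc. Amer. Math. Soc.} 2 (1996).

\bibitem{TW} B. Tshishiku and G. Walsh, On groups with $S^{2}$ Bowditch boundary, \emph{Groups Geom. Dyn.} 14 (2020).

\bibitem{Tukia} P. Tukia, Convergence groups and Gromov's metric hyperbolic spaces, \emph{New Zealand J. Math.} 23 (1994).

\bibitem{Wall} C. T. C. Wall, Poincar\'{e} duality in dimension 3, \emph{Geom. Topol. Monogr.} 7 (2004).

\end{thebibliography}

\end{document}
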